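\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm,mathtools,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title{Products of two conjugacy classes in $\SL_n(\F_q[T])$ and $\SL_n(\Z)$ with an application to Thompson's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded generation by root elements shows that a normally generating conjugacy class of a higher rank arithmetic Chevalley group covers the group in finitely many steps. We show that two steps can suffice. If $n\geq 12$ is prime to $q$, then every element of $\SL_n(\F_q[T])$ is a product of two conjugates of the permutation matrix of an $n$-cycle. For odd $n$, this is the analogue of Thompson's conjecture for these infinite groups. For all $n\geq 12$, we also find a conjugacy class $C$ in $\SL_n(\Z)$ and in $\SL_n(\F_q[T])$ such that $CC^{-1}$ contains every normal generator and the conjugation invariant word norm of $C$ has diameter at most $3$. Both results come from a criterion for an integral matrix to be a product of two integral matrices with prescribed characteristic polynomials.
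\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is said to have the \textit{Thompson property} if it has a conjugacy class $C$ with $C\cdot C=G$. In that case $C=C^{-1}$, so every element of $G$ is a commutator. Thompson conjectured that all non-abelian finite simple groups have this property. The conjecture was proven for groups of Lie type over fields with more than eight elements by Ellers and Gordeev \cite{EG}, and its weaker form about commutators, Ore's conjecture, is a theorem of Liebeck, O'Brien, Shalev and Tiep \cite{LOST}. For special linear groups over fields, precise statements are due to Lev \cite{Lev} and Sourour:

\begin{theorem}\cite{So}\label{sourour}
Let $F$ be a field and let $g\in\GL_n(F)$ be non-scalar. Let $\chi_1,\chi_2\in F[x]$ be monic polynomials of degree $n$ which split over $F$ and satisfy $\chi_1(0)\chi_2(0)=\det g$. Then $g=X_1X_2$ for matrices $X_i\in\GL_n(F)$ with characteristic polynomials $\chi_i$.
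\end{theorem}

Much less is known for arithmetic groups. For a conjugacy class $C$, let $\|G\|_C$ be the least $k$ such that each element of $G$ is a product of at most $k$ elements of $C\cup C^{-1}$. Bounded generation by root elements \cite{CK,Nica,Trost,KPV} yields upper bounds for this diameter, as observed by K\k{e}dra, Libman and Martin \cite{KLM}. In positive characteristic, Trost obtained a result which includes the following:

\begin{theorem}\cite{Trost}
Let $R$ be the ring of integers of a global function field and $n\geq3$. Then $\|\SL_n(R)\|_C$ is bounded as $C$ ranges over the normally generating conjugacy classes.
\end{theorem}

Arguments of this kind do not come close to the value $2$. The same is true for commutators. After work of Newman \cite{Newman}, Dennis and Vaserstein \cite{DV} showed that six commutators suffice in $\SL_n(\Z)$ for large $n$; see also \cite{VW}, and \cite{AM} for other words. Shalev \cite[Problem~1.4]{Shalev} asked whether one suffices. There are positive results over local rings \cite{AGKS}, and there are reciprocity obstructions in $\SL_2$ \cite{GMS}. As far as we know, the following theorem gives the first infinite arithmetic groups with the Thompson property:

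\begin{theorem}\label{thompson}
Let $n\geq12$ be prime to $q$ and set $R:=\F_q[T]$. Then every element of $\SL_n(R)$ is a product of two $\SL_n(R)$-conjugates of the permutation matrix of an $n$-cycle. Consequently, if $n$ is odd, or more generally if $x^n+(-1)^n$ has a root in $\F_q$, then $\SL_n(R)$ has the Thompson property and each of its elements is a commutator.
\end{theorem}

The first assertion is a linear counterpart of Bertram's theorem \cite{Bertram} that every even permutation is a product of two $n$-cycles.

To state our other results, recall that the \textit{level ideal} $l(g)$ of a matrix $g$ is the smallest ideal modulo which $g$ is scalar. A normal generator of $\SL_n(R)$ has $l(g)=R$.

\begin{theorem}\label{all_n}
Let $R$ be $\Z$ or $\F_q[T]$ and let $n\geq12$. Then $\SL_n(R)$ has a conjugacy class $C$ such that
\begin{enumerate}
\item $C\cdot C^{-1}$ contains every $g\in\SL_n(R)$ with $g\equiv I_n\bmod l(g)$, in particular every normal generator, and
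\item $\|\SL_n(R)\|_C\leq3$.
\end{enumerate}
\end{theorem}

Both theorems come from an integral version of Theorem~\ref{sourour}. It involves a splitting condition on polynomials that we call \textit{ampleness} (Definition~\ref{ample_def}). This condition holds for example for polynomials with unit constant term that vanish at $1$ or have coefficients in $\F_q$. For a monic $\chi$ of degree $n$ with $\chi(0)\in R^*$, put $\chi^*(x):=x^n\chi(1/x)/\chi(0)$.

\begin{theorem}\label{main_thm}
Let $R$ be $\Z$ or $\F_q[T]$, let $n\geq12$ and let $g\in\GL_n(R)$. Choose $\lambda\in R$ with $g\equiv\lambda I_n\bmod l(g)$. Let $\chi_1,\chi_2\in R[x]$ be monic of degree $n$ with $\chi_1(0)\chi_2(0)=\det g$ and $\chi_1(1)=\chi_2(1)=0$, and assume that $\chi_2/(x-1)$ is ample. Then $g=X_1X_2$ for matrices $X_i\in\GL_n(R)$ with characteristic polynomials $\chi_i$ if and only if
\begin{equation}\label{congruence}
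\chi_2(\lambda x)\equiv\lambda^n\chi_1^*(x)\mod l(g).
\end{equation}
\end{theorem}

This also settles the question of bounded generation by arbitrary unipotent matrices with the optimal constant:

\begin{corollary}\label{unipotent}
Let $R$ be $\Z$ or $\F_q[T]$ and $n\geq12$. An element $g\in\SL_n(R)$ is a product of two unipotent elements of $\SL_n(R)$ if and only if $(x-\lambda)^n\equiv(x-1)^n\bmod l(g)$. Every element is a product of three unipotent elements, and for $R=\Z$ three are needed.
\end{corollary}

We prove Theorem~\ref{main_thm} by looking for a Hessenberg matrix $Y$ for which $\det(xY-I_n)$ and $\det(xY-g)$ are prescribed. As in pole placement for linear control systems \cite{Wonham}, the first two rows of $Y$ take care of this, provided the remaining rows of $xY-g$ lose rank only at zeros of $\chi_2$. That requirement turns into the problem of generating an ideal of $R[x]$ by two polynomials of bounded degree with prescribed constant terms. We solve it with primitive roots, an idea which Cooke and Weinberger \cite{CW} and Queen \cite{Queen} introduced for products of elementary matrices. No unproven hypothesis is used.

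The second section collects definitions and the results on matrices and primes that we need. The third section solves the problem about ideals, and the fourth applies it to Hessenberg matrices. Theorem~\ref{main_thm} is proven in the fifth section, and the remaining results in the sixth. The last section describes what is left open.

\section{Basic definitions and notions}

Throughout, $R$ is $\Z$ or $\F_q[T]$ and $K$ is its field of fractions. A \textit{prime} is a prime element $\pi$ of $R$, not necessarily positive or monic, and $R_\pi$ is the completion at $\pi$. We call $\pi$ \textit{small} if $|R/\pi R|\leq7$. There are only finitely many small primes up to units. An element of $R$ is \textit{large} if its absolute value, respectively its degree, is large. An ideal $\ft$ of $R[x]$ is \textit{cofinite} if $R[x]/\ft$ is finite.

\subsection{Matrices and their minors}

We use the following normal form, due to Laffey and Reams for $\Z$ and to Stasinski for all principal ideal domains. We state the transposed version.

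\begin{theorem}\cite{LR},\cite[Theorem~5.6]{Stasinski}\label{normal_form}
Let $n\geq3$ and let $g\in R^{n\times n}$ be non-scalar. Then $g$ is $\GL_n(R)$-conjugate to a matrix with first column $(a,N,0,\dots,0)^T$, where $NR=l(g)$.
\end{theorem}

For an $r\times(r+1)$ matrix $\mathcal P$, its \textit{vector of minors} is the vector $\xi$ of signed maximal minors such that $\rho\cdot\xi$ is the determinant of $\mathcal P$ with the row $\rho$ put on top. We use the same term for transposed matrices.

\begin{lemma}\label{HB}
Let $C,D\in R^{r\times(r+1)}$ with $C$ surjective. Assume that the maximal minors of $\mathcal P:=xC-D$ generate a cofinite ideal $\ft$. Then
\begin{enumerate}
\item the vector of minors identifies the cokernel of $\mathcal P^T:R[x]^r\to R[x]^{r+1}$ with $\ft$, and
\item the $R$-span of the maximal minors is $\{f\in\ft\mid\deg f\leq r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
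The maximal minors of $xC-yD$ generate an ideal sheaf $\mathcal I$ on the regular surface $\mathbb P^1_R$. As $C$ is surjective, its zero scheme misses the section at infinity, so it is the finite scheme defined by $\ft$. By the Hilbert--Burch theorem \cite[Theorem~20.15]{Eisenbud}, the sequence
\[0\to\mathcal O(-1)^r\to\mathcal O^{r+1}\to\mathcal I(r)\to0\]
is exact. Restricting to the affine line gives (1). Taking global sections gives (2), because $\mathcal O(-1)$ has no cohomology.
\end{proof}

\begin{definition}
Let $e_1,\dots,e_s$ be the standard basis of $R^s$. An $s\times(s+1)$ matrix $C$ with columns $c_0,\dots,c_s$ is a \textit{Hessenberg block} if $c_j\in e_{j+1}+Re_1+\dots+Re_j$ for $0\leq j<s$. The last column is arbitrary.
\end{definition}

\begin{lemma}\label{scalar_pencil}
Let $C$ be a Hessenberg block over a commutative ring and let $\lambda$ be a unit. Then the maximal minors of $xC-(0\mid\lambda I_s)$ generate the unit ideal.
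\end{lemma}

\begin{proof}
Deleting the last column gives $x^s$. Deleting the first gives a polynomial with constant term $(-\lambda)^s$.
\end{proof}

\subsection{Ample polynomials and primitive roots}

\begin{definition}\label{ample_def}
A monic $\theta\in R[x]$ with $\theta(0)\in R^*$ is \textit{ample} if every coprime residue class modulo a non-zero element of $R$ contains infinitely many primes $\pi$, positive if $R=\Z$, such that $\theta$ has a root in $R_\pi$.
\end{definition}

\begin{lemma}\label{ample_examples}
A monic $\theta$ with $\theta(0)\in R^*$ is ample in each of the following cases:
\begin{enumerate}
\item $\theta(1)=0$;
\item $R=\F_q[T]$ and $\theta\in\F_q[x]$ has positive degree;
\item $R=\Z$ and $\theta$ is divisible by $x^3-x-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first case is Dirichlet's theorem. In the second, each coprime class contains primes of every large degree \cite[Chapter~4]{Rosen}, and $R_\pi$ contains $\F_{q^d}$ if $d$ divides $\deg\pi$. In the third, the Galois group of the cubic is $S_3$. Each element of its abelianization lifts to a permutation with a fixed point, so Chebotarev's theorem applies.
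\end{proof}

The next lemma follows the method of Gupta and Murty \cite{GM}.

\begin{lemma}\label{artin_Z}
Let $u,v\in\Z$ be coprime with $16\mid v$, $u\equiv3\bmod4$ and $\gcd((u-1)/2,v)=1$. Let $\beta_1,\dots,\beta_5$ be multiplicatively independent integers. Then there are infinitely many positive primes $p\equiv u\bmod v$ such that the $\beta_i$ generate a subgroup of index at most $2$ in $(\Z/p\Z)^*$.
\end{lemma}

\begin{proof}
By \cite[Lemma~1]{HB}, there are $\gg X/\log^2X$ primes $p\leq X$ with $p\equiv u\bmod v$ such that all odd prime factors of $p-1$ exceed $p^{1/5}$. If the index is larger than $2$ for such a prime, then the subgroup has order at most $Y:=X^{4/5}$. By the pigeonhole principle, $p$ then divides the numerator of a non-zero number $\prod\beta_i^{a_i}-1$ with $|a_i|\leq Y^{1/5}$. There are $O(Y)$ such numbers, each with $O(Y^{1/5})$ prime factors. This excludes only $O(X^{24/25})$ primes.
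\end{proof}

For polynomials we need a version of Bilharz' theorem \cite{Bilharz} in progressions.

\begin{lemma}\label{artin_F}
Let $R=\F_q[T]$, let $u,v\in R$ be coprime with $v\neq0$, and let $\beta$ be a divisor of $v$ whose degree is positive and prime to $q-1$. Then $\beta$ is a primitive root modulo some prime $p\equiv u\bmod v$.
\end{lemma}

\begin{proof}
Let $d$ be a large rational prime and set $\varphi:=|(R/vR)^*|$. For $z\in\F_{q^d}$, let $p_z\in R$ be its characteristic polynomial over $\F_q$. Suppose that $c\,p_z\equiv u\bmod v$ with $c\in\F_q^*$. By the symmetry of the resultant, the norm of $\beta(z)$ to $\F_q$ is $c^{-\deg\beta}$ times a non-zero constant which depends only on $d,u$ and $\beta$. Fix $c$ so that this norm generates $\F_q^*$. Then $\beta(z)$ is not an $\ell$-th power for any rational prime $\ell\mid q-1$.

Every other prime divisor $\ell$ of $q^d-1$ is congruent to $1$ modulo $d$. Let $\omega$ be a character of $(R/vR)^*$ and let $\eta$ be a character of $\F_{q^d}^*$ with $\eta^\ell=1$. Up to a constant factor, $\omega(p_z)\eta(\beta(z))$ is the value at $T-z$ of a Dirichlet character of $\F_{q^d}[T]$ modulo $v$. As $\ell$ exceeds $\varphi$ and $\deg\beta$, this character is non-trivial unless $\omega$ and $\eta$ are both trivial. By Weil's theorem, its sum over $z$ then has absolute value at most $q^{d/2}\deg v$.

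Hence $q^d/\varphi+O(q^{d/2})$ elements $z$ satisfy $c\,p_z\equiv u\bmod v$, and for at most $q^d/(\ell\varphi)+O(q^{d/2})$ of them $\beta(z)$ is an $\ell$-th power. There are $O(d)$ primes $\ell$ to consider, and $\sum1/\ell=O(\log d/d)$. So for large $d$, there is such a $z\notin\F_q$ for which $\beta(z)$ generates $\F_{q^d}^*$. Take $p:=c\,p_z$.
\end{proof}

\section{Generating an ideal of $R[x]$ by two polynomials}

This section contains the arithmetic part of the proof. We want to generate a given ideal by two polynomials whose degrees and constant terms are prescribed. We are allowed to introduce additional common zeros, as long as they lie on the curve $\theta=0$.

\begin{proposition}\label{generators}
Let $\theta$ be ample and let $B\in R[x]$ be monic of degree $m\geq8$ with $B(0)=0$. Let $\nu,H\in R-\{0\}$ and $b_0,w\in R$ be such that $b_0$ is coprime to $H$ and $H-wb_0$ is coprime to $\nu$. Let $\fu=(t,x-c)$, where $t\neq0$ is coprime to $\nu Hc$ and to all small primes. Then there are $b\in b_0+\nu HR$, a monic polynomial $P$ of degree $m$ and a polynomial $h$ of degree at most $m$ such that
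\begin{enumerate}
\item $P\equiv B\bmod\nu$, $P(0)=\nu b$ and $h(0)=H-wb$;
\item $(P,h)=\fu\fa$ for an ideal $\fa$ which contains $\theta$ and a non-zero element of $R$ coprime to $\nu t$;
\item $wP(1)+\nu h(1)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo $P$, the polynomial $h$ will be a product of powers of six linear polynomials $\beta_i-\Lambda x$. The proof has five steps.

\textit{Step 1: The slope $\Lambda$.} Pick a non-zero $b_1\in b_0+\nu HR$ coprime to $t$ and set $\nu_1:=\nu b_1$. Then $H-wb_1$ is coprime to $\nu_1$. Let $\nu_2$ be the product of $\nu_1H$ and the small primes. It is coprime to $t$. Pick $a\equiv H-wb_1\bmod\nu_1$ coprime to $\nu_2$.

Choose distinct elements $D_0=0,D_1,\dots,D_5$ of $R$ such that $D_i\equiv1-a\bmod\nu_2$ for $i\geq1$, and such that $c+D_0,\dots,c+D_5$ are distinct and non-zero modulo every prime divisor of $t$. Choose a non-zero multiple $\Lambda$ of $\nu_2^4\prod_{i<j}(D_i-D_j)$ with $\Lambda\equiv1\bmod t$. We take it positive if $R=\Z$, and so large that no $(D_i-D_j)/\Lambda$ is a root of $\theta$.

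Fix $\beta^0\equiv a\bmod\nu_2$ such that all $\beta^0+D_i$ are coprime to $\Lambda$. This is automatic at the primes dividing $\nu_2$, and the other prime divisors of $\Lambda$ are not small. For a polynomial $E$ of degree $m$ we write $E[\beta]:=\Lambda^mE(\beta/\Lambda)$. Note that $B[\beta]\equiv\beta^m\bmod\Lambda$.

\textit{Step 2: The additional zeros.} As $\theta$ is ample, there are large, pairwise non-associate primes $\pi_0,\dots,\pi_5$ and roots $\zeta_i\in R_{\pi_i}$ of $\theta$ such that the elements $v_0:=t\pi_0$ and $v_i:=\pi_i$ for $i\geq1$ satisfy
\begin{equation}\label{values}
v_i\equiv B[\beta^0+D_i]+\Lambda^m\nu_1\mod\Lambda^{m+1}\qquad(0\leq i\leq5).
\end{equation}
If $R=\Z$, we take $\pi_1$ of the same sign as $\nu_1$. Since the $\pi_i$ are large, they divide neither $\Lambda t$ nor the numerator of any $\theta((D_j-D_k)/\Lambda)$, and $v_i+\Lambda^m\nu_1\neq0$.

\textit{Step 3: The linear polynomials and the primitive roots.} We choose a large $\beta\in R$ such that the elements $\beta_i:=\beta+D_i$ satisfy the following conditions:
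\begin{itemize}
\item[(a)] $\beta\equiv\beta^0\bmod\Lambda^{m+1}$ and $\beta\equiv c\bmod t$;
\item[(b)] $\beta_i\equiv\Lambda\zeta_i+\pi_i\bmod\pi_i^2$ for all $i$;
\item[(c)] $\beta_i$ is coprime to $v_j(v_j+\Lambda^m\nu_1)$ for all $i,j$.
\end{itemize}
Conditions (a) and (b), together with the choices made above, imply that the $\beta_i$ are coprime to $\Lambda t\pi_0\cdots\pi_5$. At each of the finitely many other primes occurring in (c), at most six residues of $\beta$ are excluded, and these primes are not small. So all $\beta$ in a suitable residue class satisfy (a)--(c).

The $\beta_i$ are pairwise coprime, as their differences divide $\Lambda$. Hence the conditions
\begin{equation}\label{class_p}
p\equiv1\bmod\Lambda,\qquad\Lambda^m\nu_1p\equiv v_i\bmod\beta_i\quad(0\leq i\leq5)
\end{equation}
define a coprime residue class modulo $\Lambda\beta_0\cdots\beta_5$. We claim that, for a suitable $\beta$, this class contains a prime $p$ such that $\beta_1,\dots,\beta_5$ generate $(R/pR)^*$.

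If $R=\F_q[T]$, take $\deg\beta\equiv1\bmod(q-1)$ and apply Lemma~\ref{artin_F} to $\beta_1$.

If $R=\Z$, we require in addition that each of $\beta_1,\dots,\beta_5$ be divisible by a further new prime, which makes them multiplicatively independent. We look for $p=-p'$ with $p'>0$. Then (\ref{class_p}) says that $p'\equiv-1\bmod\Lambda$, where $16\mid\Lambda$, and by (c) it implies $p'\not\equiv1$ modulo each prime divisor of each $\beta_i$. So Lemma~\ref{artin_Z} applies, and it remains to make $\beta_1$ a quadratic non-residue. Set $\Delta:=\pi_1\nu_1\Lambda^m>0$. Quadratic reciprocity and $p'\equiv3\bmod4$ give
\[
\left(\frac{\beta_1}{p'}\right)={\rm sgn}(\beta_1)\left(\frac{-p'}{|\beta_1|}\right)={\rm sgn}(\beta_1)\left(\frac{\Delta}{|\beta_1|}\right).
\]
As $\Delta>0$, the last Jacobi symbol is an even Dirichlet character evaluated at $\beta_1$. It depends only on $\beta$ modulo $\Lambda^2\pi_1$, which is fixed. So one of the two signs of $\beta$ makes the left side equal to $-1$. This proves the claim.

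Set $b:=b_1p$ and $\ell_i:=\beta_i-\Lambda x$. Then $b\in b_0+\nu HR$. We have $\beta_0\equiv H-wb\bmod\nu_1$ and $\beta_i\equiv1\bmod\nu_1$ for $i\geq1$, and $H\beta_0$ is coprime to $p$. By the claim, there are integers $j_1,\dots,j_5\geq1$ such that $h_0:=\ell_0\ell_1^{j_1}\cdots\ell_5^{j_5}$ satisfies
\begin{equation}\label{h_at_zero}
h_0(0)\equiv H-wb\mod\nu b.
\end{equation}

\textit{Step 4: The polynomial $P$.} For $\kappa_0,\dots,\kappa_5,\kappa\in R$, put
\[
P:=B+\nu b+\Lambda x\Bigl(\sum_{i=0}^5\kappa_i\prod_{j\neq i}\ell_j+\kappa\prod_{j=0}^5\ell_j\Bigr).
\]
As $m\geq8$, this is monic of degree $m$. It satisfies $P\equiv B\bmod\nu$ and $P(0)=\nu b$. Further,
\[
P[\beta_i]=B[\beta_i]+\Lambda^m\nu_1p+\kappa_i\Lambda^m\beta_i\prod_{j\neq i}(D_j-D_i).
\]
By (\ref{values}), (\ref{class_p}) and $B(0)=0$, the element $v_i-B[\beta_i]-\Lambda^m\nu_1p$ is divisible by $\Lambda^{m+1}\beta_i$. So we can choose the $\kappa_i$ such that $P[\beta_i]=v_i$ for all $i$, whatever $\kappa$ is. As $R[x]/(\ell_i)=R[1/\Lambda]$, conditions (a) and (b) now give
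\begin{equation}\label{linear_ideals}
(P,\ell_0)=\fu\cdot(\pi_0,x-\zeta_0),\qquad(P,\ell_i)=(\pi_i,x-\zeta_i)\quad(i\geq1).
\end{equation}
Here $\zeta_i$ stands for a sufficiently close approximation in $R$.

It remains to choose $\kappa$. Let $J\geq2$ be at least as large as all $j_i$. For $i\geq1$, the element $P(\zeta_i)$ is divisible by $\pi_i$. The coefficient $\Lambda\zeta_i\prod_j\ell_j(\zeta_i)$ of $\kappa$ in it has $\pi_i$-adic valuation exactly $1$ by (b). Also fix a prime $\varpi$ that does not divide $\Lambda t\pi_0\cdots\pi_5\prod_j\ell_j(1)$; this product is non-zero since $\beta$ is large. By the Chinese Remainder Theorem, we can choose $\kappa$ with
\[
P(\zeta_i)\equiv0\bmod\pi_i^J\quad(1\leq i\leq5),\qquad P(1)\equiv0\bmod\varpi.
\]

\textit{Step 5: The polynomial $h$.} Fix $i\geq1$ and write $P=(x-\zeta_i)U+P(\zeta_i)$ over $R_{\pi_i}$. At $x=\beta_i/\Lambda$, both $P$ and $x-\zeta_i$ have valuation $1$. So $U$ is a unit at the maximal ideal $(\pi_i,x-\zeta_i)$, which is the only maximal ideal containing $P$ and $\ell_i$. Localize there. As $\pi_i\in(P,\ell_i)$, we have $\pi_i^J\in(P,\ell_i^{j_i})$, and hence $x-\zeta_i\in(P,\ell_i^{j_i})$. Since $\ell_i(\zeta_i)$ has valuation $1$, it follows that
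\[(P,\ell_i^{j_i})=(\pi_i^{j_i},x-\zeta_i).\]
Together with (\ref{linear_ideals}), this yields $(P,h_0)=\fu\fa$ for
\[\fa:=(\pi_0,x-\zeta_0)\prod_{i=1}^5(\pi_i^{j_i},x-\zeta_i).\]
The factors of $\fa$ are comaximal and contain $\theta$, so $\theta\in\fa$.

Reduce $h_0$ modulo $P$. By (\ref{h_at_zero}), we can then add a constant multiple of $P$ to obtain $h$ with $\deg h\leq m$, $h(0)=H-wb$ and $(P,h)=(P,h_0)$. This proves (1) and (2). Last, $P$ and $h$ have no common zero modulo $\varpi$, and $\varpi$ divides $P(1)$. Hence $\varpi$ does not divide $wP(1)+\nu h(1)$, which proves (3).
\end{proof}

\section{Hessenberg blocks with prescribed degeneration}

The goal of this section is the following statement.

\begin{proposition}\label{block}
Let $\theta$ be ample and $s\geq10$. Let $v\in R^s$ and $A\in R^{s\times s}$ be such that $(v\mid A)$ is surjective. Then, after replacing $(v,A)$ by $(Sv,SAS^{-1})$ for a suitable $S\in\GL_s(R)$, there is a Hessenberg block $C$ such that the maximal minors of $xC-(v\mid A)$ generate a cofinite ideal containing $(x-1)\theta$.
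\end{proposition}

We choose all but the last two columns of $C$ by an elementary induction in the first subsection. In the second, the last two columns are obtained from Proposition~\ref{generators}.

\subsection{The middle columns}

\begin{lemma}\label{middle}
Let $A\in R^{s\times s}$ satisfy $A_{ij}=0$ for $i>j+1$, and assume that its first $s-2$ columns $A_1,\dots,A_{s-2}$ are linearly independent modulo every prime. Let $M\in R-\{0\}$. Then there are vectors $c_j\in e_{j+1}+Re_1+\dots+Re_j$ for $1\leq j\leq s-2$ with the following property. The maximal minors of the $(s-1)\times(s-2)$ matrix formed by the first $s-1$ entries of the columns $xc_j-A_j$ generate an ideal $(t,x-c)$, where $t\neq0$ is coprime to $Mc$.
\end{lemma}

\begin{proof}
We may assume that $M$ is not a unit. Set $d_j:=A_{j+1,j}$. Let $y_j$ and $a_j$ consist of the first $j$ entries of $c_j$ and $A_j$. Up to sign, the vector of minors of the upper left $(j+1)\times j$ submatrix is given by
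\[
\upsilon^{(0)}=(1),\qquad\upsilon^{(j)}=\bigl((x-d_j)\upsilon^{(j-1)},-R_j\bigr),\qquad R_j:=\upsilon^{(j-1)}\cdot(xy_j-a_j).
\]
Its first entry is the monic polynomial $(x-d_1)\cdots(x-d_j)$. Modulo a prime $\pi$, let $\gamma_j$ be the monic greatest common divisor of its entries. Then
\[\gamma_j=\gamma_{j-1}\cdot\gcd(x-d_j,R_j/\gamma_{j-1}).\]
By the assumption on $A$, the polynomial $\gamma_j$ does not vanish at $0$. So the second factor is $1$ if $\pi\mid d_j$. If $\pi\nmid d_j$, we can make it $1$ by a choice of $y_j$ modulo $\pi$, since $\upsilon^{(j-1)}/\gamma_{j-1}$ does not vanish at $d_j$.

We make this choice at all primes which divide $M$ or have $\gamma_{j-1}\neq1$. By induction, $\deg\gamma_j\leq1$ for every $\pi$, and $\gamma_j=1$ for $\pi\mid M$. As one entry is monic, the entries of $\upsilon^{(j)}$ are then coprime over $K$. So $\gamma_j\neq1$ for only finitely many $\pi$, and the induction can continue.

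The quotient of $R[x]$ by the entries of $\upsilon^{(s-2)}$ is therefore a finite $R$-module, and modulo each prime it is generated by $1$. So it is $R/tR$ for some $t\neq0$ coprime to $M$. The image $c$ of $x$ is a unit in it, since no $\gamma_{s-2}$ vanishes at $0$.
\end{proof}

\subsection{The last two columns}

\begin{lemma}\label{nonzero_v}
Proposition~\ref{block} holds for all $s\geq9$ if $v\neq0$.
\end{lemma}

\begin{proof}
We number the columns from $0$ to $s$.

\textit{Step 1: A normal form.} Adding multiples of column $0$ to the other columns changes neither the ideal of minors nor the property of being a Hessenberg block. So we may replace $A$ by $A+v\tau$ for a row $\tau$, and hence assume $\det A\neq0$.

Write $v=\nu v'$ with $\nu\in R$ and $v'$ primitive. Modulo each prime divisor of $\det A$, the kernel of $A$ is a line, since $(v\mid A)$ is surjective. Choose a linear form $\phi_s$ with $\phi_s(v')=1$ which is non-zero on each of these finitely many lines. Extend it successively to a basis $\phi_s,\dots,\phi_1$ of the dual of $R^s$ such that $\phi_iA$ lies in the span of $\phi_{i-1},\dots,\phi_s$ for $i\geq2$. Subtracting multiples of $\phi_s$, we get $\phi_i(v')=0$ for $i<s$. In the dual basis we have $v=\nu e_s$, and $A$ satisfies the assumptions of Lemma~\ref{middle}. The last row of $(v\mid A)$ has the form $(\nu,0,\dots,0,d,d')$.

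Let $\upsilon$ be the vector $\upsilon^{(s-2)}$ from the proof of Lemma~\ref{middle}. Its value $\upsilon(0)$ depends only on $A$ and is non-zero modulo every prime. The linear form $(\upsilon(0),0)$ on $R^s$ kills columns $0,\dots,s-2$ of $(v\mid A)$. Let $-F_0$ and $-H_0$ be its values on the last two columns. Surjectivity shows that $F_0$ and $H_0$ are coprime. Modulo a prime divisor of $\nu$, the last coordinate is a second, independent linear form which kills columns $0,\dots,s-2$. Therefore
\begin{equation}\label{unit_det}
dH_0-d'F_0\text{ is coprime to }\nu.
\end{equation}

As $(\nu,d,d')=R$, we can choose $y\in R$ such that
\[w:=yd-d'\text{ is coprime to }\nu\quad\text{and}\quad H:=H_0-yF_0\neq0.\]
Choose $\gamma_0\in R$ with $1-\gamma_0w\equiv d\bmod\nu$ and set $b_0:=\gamma_0H-F_0$. Then $b_0$ is coprime to $H$. Moreover $H-wb_0\equiv dH+wF_0=dH_0-d'F_0\bmod\nu$, so $H-wb_0$ is coprime to $\nu$ by (\ref{unit_det}).

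Now choose $c_1,\dots,c_{s-2}$ by Lemma~\ref{middle}, with $M$ the product of $\nu H$ and the small primes. Let $\fu=(t,x-c)$ be the resulting ideal, which is generated by the entries of $\upsilon$.

\textit{Step 2: The last two columns as polynomials.} Column $0$ of $xC-(v\mid A)$ is $xe_1-\nu e_s$. So up to sign, the $s\times(s-1)$ matrix formed by columns $0,\dots,s-2$ has the vector of minors
\[\xi=(\nu\upsilon,B),\qquad B:=x\upsilon_1.\]
Here $B\in\fu$ is monic of degree $m:=s-1\geq8$. By Lemma~\ref{HB}(1), $\xi$ identifies the cokernel of this matrix with the cofinite ideal $\ft':=(B)+\nu\fu$. Let $f_1$ and $f_2$ be the products of $\xi$ with the last two columns of $xC-(v\mid A)$. The cokernel of $xC-(v\mid A)$ is then $\ft'/(f_1,f_2)$.

We let the last entry of $c_s$ be $y$. The first $s-1$ entries of $c_{s-1}$ and $c_s$ are still free. By Lemma~\ref{HB}(2), and since $x$ is a unit modulo $\fu$, they can be chosen so as to realize any pair
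\begin{equation}\label{pairs}
f_1=(x-d)B+\nu E_1,\qquad f_2=(yx-d')B+\nu E_2
\end{equation}
with $E_1,E_2\in\fu$ of degree at most $s-1$ and $E_1(0)=F_0$, $E_2(0)=H_0$.

\textit{Step 3: The choice of $f_1$ and $f_2$.} Let $b,P,h$ and $\fa$ be given by Proposition~\ref{generators}. We can write $b=\gamma H-F_0$ with $\gamma\equiv\gamma_0\bmod\nu$. Put
\[
f:=wP+\nu h,\qquad f_1:=(x-1)P+\gamma f,\qquad f_2:=yf_1+f.
\]
These polynomials lie in $\fu$. Their coefficients of $x^s$ are $0$, $1$ and $y$, and they have no higher terms. Modulo $\nu$ we have $f\equiv wB$, hence $f_1\equiv(x-d)B$ and $f_2\equiv(yx-d')B$. Further, $f(0)=\nu H$, so $f_1(0)=\nu F_0$ and $f_2(0)=\nu H_0$. As $\nu$ is a unit modulo $\fu$, the pair $f_1,f_2$ has the form (\ref{pairs}). This defines $C$.

Next, we check locally that $(P,f)=(P,\nu h)=\ft'\fa$. At a maximal ideal containing $\nu$, the ideals $\fu$ and $\fa$, and hence $(P,h)$, are trivial. There $(P,\nu h)=(P,\nu)=(B,\nu)=\ft'$. At any other maximal ideal, $(P,\nu h)=\fu\fa$ and $\ft'=\fu$.

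So we have a chain
\[\ft'\supset(P,f)\supset((x-1)P,f)=(f_1,f_2).\]
The first quotient is $R[x]/\fa$, because $\fa$ and $\ft'$ are comaximal. The second is $R[x]/(x-1,f(1))$, because $P$ and $f$ have no common factor. The ideal of maximal minors of $xC-(v\mid A)$ is the Fitting ideal of $\ft'/(f_1,f_2)$. It therefore contains the product $\fa\cdot(x-1,f(1))$ of the Fitting ideals of the two quotients. This product contains $(x-1)\theta$, and it is cofinite since $f(1)\neq0$.
\end{proof}

Now we can prove Proposition~\ref{block}:

\begin{proof}
By Lemma~\ref{nonzero_v}, we may assume $v=0$, so that $A\in\GL_s(R)$. If $A$ is scalar, then any Hessenberg block works by Lemma~\ref{scalar_pencil}.

Otherwise, choose the basis such that $e_1$ is not an eigenvector of $A$. The last $s-1$ rows of $A$ form a surjective matrix $(v_1\mid A_1)$ with $v_1\neq0$. After a change of the last $s-1$ basis vectors, Lemma~\ref{nonzero_v} provides a Hessenberg block $C_1$ for this matrix, with ideal of minors $\ft_1$. Put $C:=\left(\begin{smallmatrix}1&0\\0&C_1\end{smallmatrix}\right)$ and let $\ft$ be the ideal of maximal minors of $xC-(0\mid A)$. Column $0$ of this matrix is $xe_1$, so $\ft$ and $\ft_1$ agree after inverting $x$. Both are comaximal with $x$ by surjectivity. Hence $\ft=\ft_1$.
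\end{proof}

\section{Prescribing the characteristic polynomials}

In this section we prove Theorem~\ref{main_thm}. Condition (\ref{congruence}) is necessary, because $g=X_1X_2$ implies $X_2\equiv\lambda X_1^{-1}\bmod l(g)$. If $g$ is scalar, then it is sufficient as well: take for $X_1$ the companion matrix of $\chi_1$. For non-scalar $g$, we prove a slightly more precise statement, which will be needed in the next section.

\begin{proposition}\label{precise}
Let $g,\lambda,\chi_1,\chi_2$ be as in Theorem~\ref{main_thm}, with $g$ non-scalar, and assume (\ref{congruence}). Let $\theta$ be an ample divisor of $\chi_2/(x-1)$. Then, after conjugating $g$ in $\GL_n(R)$, there is a $Y\in\GL_n(R)$ such that
\begin{enumerate}
\item $Y$ and $Y^{-1}g$ have the characteristic polynomials $\chi_1$ and $\chi_2$;
\item $Ye_1=e_1$, and $R^n/Re_1$ is a cyclic $R[Y]$-module;
\item the maximal minors of $xY-g$ with its second row deleted generate an ideal containing $(x-\lambda)(x-1)\theta$.
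\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{normal_form}, we may assume $ge_1=ae_1+Ne_2$ with $NR=l(g)$. As $a\equiv\lambda\bmod N$, adding a multiple of $e_1$ to $e_2$ achieves $a=\lambda$. The last $n-2$ rows of $g$ have the form $(0\mid v\mid A)$ with $(v\mid A)$ surjective. After a change of $e_3,\dots,e_n$, Proposition~\ref{block} gives a Hessenberg block $C$ such that the vector of minors $\xi$ of $xC-(v\mid A)$ generates a cofinite ideal $\ft$ containing $(x-1)\theta$. Set
\[
Y:=\begin{pmatrix}1&\rho_1\\0&\rho_2\\0&C\end{pmatrix},
\]
where the rows $\rho_1,\rho_2\in R^{n-1}$ are still to be chosen. Then (2) holds, since $e_2$ generates the quotient. Also (3) holds, since the minors in question include the entries of $(x-\lambda)\xi$.

Put $\varepsilon:=(-1)^n\chi_1(0)\in R^*$. To prove (1), it suffices to arrange
\[\det(xY-I_n)=\varepsilon\chi_1^*\quad\text{and}\quad\det(xY-g)=\varepsilon\chi_2,\]
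because comparing leading coefficients then gives $\det Y=\varepsilon$.

Let $\xi'$ be the vector of minors of $xC-(0\mid I_{n-2})$. We have
\[\det(xY-I_n)=(x-1)(x\,\rho_2\cdot\xi'-\xi'_1).\]
By Lemmas~\ref{scalar_pencil} and \ref{HB}(2), the product $\rho_2\cdot\xi'$ can be any polynomial of degree at most $n-2$. So the determinant can be any polynomial of degree at most $n$ which vanishes at $1$ and has constant term $(-1)^n$. The polynomial $\varepsilon\chi_1^*$ is of this kind, and we choose $\rho_2$ accordingly. This does not involve $\rho_1$.

Let $G$ be the value of $\det(xY-g)$ for $\rho_1=0$. The first column of $xY-g$ is $(x-\lambda,-N,0,\dots,0)^T$. Expanding along it shows that $G\in\ft$ and that, for any $\rho_1$,
\[\det(xY-g)=G+Nx\,\rho_1\cdot\xi.\]
The polynomials $G$ and $\varepsilon\chi_2$ have the same leading coefficient $\varepsilon$ and the same constant term $(-1)^n\det g$. They are also congruent modulo $N$, since by (\ref{congruence})
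\[G(\lambda x)\equiv\lambda^n\det(xY-I_n)=\varepsilon\lambda^n\chi_1^*(x)\equiv\varepsilon\chi_2(\lambda x)\mod N\]
and $\lambda$ is a unit modulo $N$. Hence $\varepsilon\chi_2-G=NxE$ for a polynomial $E$ of degree at most $n-2$.

The left side lies in $\ft$. Now $x$ is a unit modulo $\ft$, as $(v\mid A)$ is surjective. Also $N$ is a unit modulo $\ft$, by Lemma~\ref{scalar_pencil} applied over $R/NR$. So $E\in\ft$. By Lemma~\ref{HB}(2), there is a $\rho_1$ with $\rho_1\cdot\xi=E$. This finishes the proof.
\end{proof}

Taking $X_1:=Y$ and $X_2:=Y^{-1}g$ completes the proof of Theorem~\ref{main_thm}.

\section{Products of conjugacy classes}

To pass from characteristic polynomials to conjugacy classes, we view a matrix with characteristic polynomial $\chi$ as an $R[x]/(\chi)$-module structure on $R^n$, as in the correspondence of Latimer and MacDuffee. We call the matrix \textit{cyclic} if this module is free of rank one. Equivalently, the matrix is $\GL_n(R)$-conjugate to the companion matrix of $\chi$. Inverses and transposes of invertible cyclic matrices are cyclic.

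\subsection{The proof of Theorem~\ref{thompson}}

\begin{lemma}\label{separable}
Let $R=\F_q[T]$ and let $\chi\in\F_q[x]$ be monic and separable of degree $n$. Then the matrices in $R^{n\times n}$ with characteristic polynomial $\chi$ form a single orbit under conjugation by $\SL_n(R)$.
\end{lemma}

\begin{proof}
We have $R[x]/(\chi)=\prod_iF_i[T]$ for finite fields $F_i$. The component of the module at $F_i[T]$ is torsion-free of rank one, and so it is free. Thus all these matrices are cyclic. The centralizer of each contains $\prod_iF_i^*$, on which the determinant takes every value in $\F_q^*=R^*$.
\end{proof}

Now let $n\geq12$ be prime to $q$ and let $g\in\SL_n(\F_q[T])$. Take $\chi_1=\chi_2=x^n-1$. Then $\chi_2/(x-1)$ is ample by Lemma~\ref{ample_examples}(2). We have $\chi_1^*=\chi_1$, and (\ref{congruence}) holds because $\lambda^n\equiv\det g=1\bmod l(g)$. By Theorem~\ref{main_thm} and Lemma~\ref{separable}, $g$ is a product of two conjugates of the permutation matrix $\sigma$ of an $n$-cycle.

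If $z\in\F_q$ is a root of $x^n+(-1)^n$, then $z\sigma\in\SL_n(R)$ and $z^{2n}=1$. Applying the above to $z^{-2}g$ shows that the conjugacy class $C$ of $z\sigma$ satisfies $C\cdot C=\SL_n(R)$. In particular $C=C^{-1}$, and every element is a commutator. \qed

\subsection{The proof of Theorem~\ref{all_n}}

In both cases we choose a monic $\chi$ of degree $n$ with $\chi(1)=0$ and $\chi(0)=(-1)^n$, and let $C$ be the conjugacy class of its companion matrix. We apply the previous section with $\chi_1=\chi^*$, $\chi_2=\chi$ and $\lambda=1$, for which (\ref{congruence}) is trivially true. Note that $C^{-1}\cdot C=C\cdot C^{-1}$.

For $R=\F_q[T]$, let $\chi$ be the product of $x-1$ and the minimal polynomial of a generator of the norm one subgroup of $\F_{q^{n-1}}^*$. This subgroup lies in no proper subfield, so $\chi$ is separable of degree $n$. Then (1) follows from Theorem~\ref{main_thm} and Lemma~\ref{separable}.

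For $R=\Z$, set
\[
\theta:=x^3-x-1,\qquad\theta_1:=1+(x-1)\,\theta\cdot\bigl(x^{n-8}+(-1)^n-1\bigr),\qquad\chi:=(x-1)\,\theta\,\theta_1.
\]
The three factors of $\chi$ are pairwise comaximal, so
\[\Z[x]/(\chi)=\Z\times\Z[x]/(\theta)\times\Z[x]/(\theta_1).\]
The unit $(-1,1,1)$ has norm $-1$. Hence $C$ consists of all cyclic matrices with characteristic polynomial $\chi$.

Let $g\equiv I_n\bmod l(g)$. If $g$ is scalar, then $g=I_n$ and there is nothing to prove. Otherwise, let $Y$ be given by Proposition~\ref{precise} for the ample divisor $\theta$. As $x-1$ and $\chi^*/(x-1)$ are comaximal, part (2) of that proposition shows that $Y$ is cyclic. So $Y\in C^{-1}$.

It remains to show that $X:=Y^{-1}g$ is cyclic. Let $L$ be the quotient of $\Z[x]^n$ by the span of the rows of $xY-g=Y(xI_n-X)$. This is $\Z^n$ with $x$ acting by $X^T$, and it splits into three components. The first two are torsion-free of rank one over $\Z$ and over $\Z[x]/(\theta)$. The latter ring is the ring of integers of the cubic field of discriminant $-23$, which has class number one. So these two components are free.

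The second column of the adjugate of $xY-g$ defines a homomorphism $L\to\Z[x]/(\chi)$. By Proposition~\ref{precise}(3), its image contains $(x-1)^2\theta$, which is a unit modulo $\theta_1$. So the third component of $L$ surjects onto $\Z[x]/(\theta_1)$. Both are free abelian groups of the same rank, so this is an isomorphism. Hence $X\in C$, which proves (1).

For (2), let $g\in\SL_n(R)$ be arbitrary. Choose a basis of $R^n$ with $ge_1\in Re_1+Re_2$. As $C$ is invariant under conjugation by $\GL_n(R)$, there is an $X\in C$ with $Xe_1=e_3$. Then $ge_1$ and $Xe_1$ are linearly independent modulo every prime. So $l(X^{-1}g)=R$, and (1) gives $g\in C\cdot C\cdot C^{-1}$. \qed

\subsection{The proof of Corollary~\ref{unipotent}}

The first assertion is Theorem~\ref{main_thm} for $\chi_1=\chi_2=(x-1)^n$, which applies by Lemma~\ref{ample_examples}(1). For the second, choose a basis as in the last paragraph and a transvection $X$ with $Xe_1=e_1+e_3$. Again $l(X^{-1}g)=R$, so $X^{-1}g$ is a product of two unipotent matrices. Last, let $p\equiv1\bmod n$ be a rational prime and let $\lambda\neq1$ be an $n$-th root of unity modulo $p$. A lift of $\lambda I_n$ to $\SL_n(\Z)$ is not a product of two unipotent matrices. \qed

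\section{Closing remarks}

First, some arithmetic input such as Lemmas~\ref{artin_Z} and \ref{artin_F} cannot be avoided. Theorem~\ref{thompson} is false for $\mathbb C[T]$ in place of $\F_q[T]$, since $\SL_n(\mathbb C[T])$ has infinite commutator width \cite{DV}. The exponents $j_i$ in the proof of Proposition~\ref{generators} can be as large as the order of $(R/pR)^*$, so the matrices we produce can be far larger than $g$.

Second, we have not proven the Thompson property for $\SL_n(\Z)$. What is missing in Theorem~\ref{all_n} are the elements congruent to a scalar other than $1$. Reducing modulo primes $p\equiv1\bmod n$ shows that a class $C$ with $C\cdot C=\SL_n(\Z)$ must have characteristic polynomial $x^n+(-1)^n$. This polynomial is inseparable modulo the prime divisors of $n$, and our construction does not control the conjugacy class at those primes. The same difficulty occurs in $\SL_n(\F_q[T])$ when $n$ is not prime to $q$. For even $n$ prime to $q$, the obstacle is instead that the method needs an eigenvalue in $R$.

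Third, the bound $n\geq12$ is an artifact of the proof, and we do not know what happens for $3\leq n\leq11$. We also used that $R$ is a principal ideal domain in order to identify consecutive quotients in a flag. It would be interesting to extend the results to all rings of integers in global function fields, and to the other Chevalley groups.

\end{document}
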